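\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.4cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\cc}[1]{\mathbf{#1}}
\newcommand{\Ppoly}{\cc{P}/\mathrm{poly}}
\newcommand{\FPpoly}{\cc{FP}/\mathrm{poly}}
\newcommand{\NC}{\cc{NC}^1}
\newcommand{\TC}{\cc{TC}^0}
\newcommand{\ModP}{\cc{Mod}_p\cc{P}}
\newcommand{\ParP}{{\oplus}\cc{P}}
\newcommand{\EF}{\mathsf{EF}}
\newcommand{\iEF}{\mathsf{iEF}}
\newcommand{\VTC}{\mathsf{VTC}^0}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\ttf}{\operatorname{tt}}
\newcommand{\LB}{\operatorname{LB}}
\newcommand{\Pass}{\operatorname{Pass}}
\DeclareMathOperator*{\Maj}{Maj}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
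\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{From Frege Lower Bounds to Circuit Lower Bounds\\ via Low-Degree Tests}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Arteche, Khaniki, Pich and Santhanam \cite{AKPS24} considered Implicit Extended Frege with axioms asserting the average-case hardness of a Boolean function. They proved that a superpolynomial lower bound for this system implies $\#\cc{P}\not\subseteq\FPpoly$, and asked whether the same holds for Gentzen's system $\mathsf G$ or for Extended Frege ($\EF$).

We show that it holds for $\EF$, with weaker axioms and a stronger conclusion. Let $h$ be any family of Boolean functions and let $0<\epsilon<1$. If $\EF$ with axioms asserting that $h$ has no circuits of size $2^{\epsilon n}$ is not polynomially bounded, then $\ParP\not\subseteq\Ppoly$, and indeed $\ModP\not\subseteq\Ppoly$ for every prime $p$. The same theorem connects Frege with $\NC$ and $\TC$-Frege with $\TC$, and it has a quantitative form for weaker hardness axioms. The proof replaces the sum-check protocol by a low-degree test for Nullstellensatz certificates, whose soundness can be proved without mentioning an exponential sum.
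\end{abstract}

\section{Introduction}

The systems $\TC$-Frege, Frege and Extended Frege reason with constant-depth threshold formulas, Boolean formulas and Boolean circuits, respectively. No superpolynomial lower bound is known for any of them. A common explanation is that we cannot prove explicit lower bounds for the corresponding computational models either. To justify this explanation one would have to show that a lower bound on the length of proofs \emph{implies} an explicit circuit lower bound.

Few implications of this kind are known. Grochow and Pitassi \cite{GP18} proved that lower bounds for the Ideal Proof System separate $\cc{VP}$ from $\cc{VNP}$. That system has a randomized verifier, and the conclusion is algebraic. Beyersdorff, Bonacina, Chew and Pich \cite{BBCP20} proved that the quantified system $\EF+\forall\mathsf{red}$ fails to be polynomially bounded exactly when $\cc{PSPACE}\not\subseteq\Ppoly$ or $\EF$ is not polynomially bounded, which leaves the propositional question open. Pich and Santhanam \cite{PS23} derived $\cc{NP}\not\subseteq\Ppoly$ from $\EF$ lower bounds under two hypotheses: the feasible provability of an exponential circuit lower bound, and the feasible provability of a reduction basing one-way functions on the hardness of $\cc{NP}$. No such reduction is known to exist. They also noticed that an implication with no hypothesis at all would prove $\cc{NEXP}\not\subseteq\Ppoly$.

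The closest result to ours, and to our knowledge the best of its kind so far, is due to Arteche, Khaniki, Pich and Santhanam \cite{AKPS24}. They add to Implicit Extended Frege ($\iEF$) axioms saying that circuits of size $2^{n/4}$ cannot approximate a function $h_n$, and show that a superpolynomial lower bound for the resulting system implies $\#\cc{P}\not\subseteq\FPpoly$. The system $\iEF$ handles succinctly described proofs of exponential length and is believed to be much stronger than $\EF$. This strength is used to prove the soundness of the sum-check protocol, where the messages of the prover are compared with exponentially long sums. One of the two open problems in \cite{AKPS24} asks whether $\mathsf G$, or even $\EF$, can take the place of $\iEF$.

\subsection*{Contributions}

We solve this problem, and the solution applies to systems below $\EF$ as well. Let $\calC$ be one of the non-uniform classes $\TC$, $\NC$ and $\Ppoly$, so that $\calC$-Frege is $\TC$-Frege, Frege or $\EF$. The formula $\ttf_\calC(h_n,s)$ says that no $\calC$-circuit of size $s$ computes the function $h_n$, which is given by its truth table.

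\begin{theorem}[Main theorem, see Theorem~\ref{thm:main}]\label{thm:intro}
Let $h=\{h_n\}$ be any family of Boolean functions, let $0<\epsilon<1$ and let $n_0\in\mathbb N$. If $\calC$-Frege extended by the axioms $\ttf_\calC(h_n,2^{\epsilon n})$, $n\ge n_0$, is not polynomially bounded, then $\ModP\not\subseteq\calC$ for every prime $p$. In particular, $\ParP\not\subseteq\calC$.
\end{theorem}

When $h\in\cc{E}$ and the axioms are true, the extended system is an ordinary Cook--Reckhow proof system. The same goes for $h\in\cc{NE}\cap\cc{coNE}$ if proofs include witnesses for the truth tables they use. The case $\calC=\Ppoly$ implies the main theorem of \cite{AKPS24}, and Theorem~\ref{thm:intro} improves on it in three respects.
\begin{enumerate}
\item \emph{The proof system.} A lower bound for $\EF$ with the axioms suffices in place of one for $\iEF$ with the axioms. For Frege and $\TC$-Frege we know of no earlier connection of this kind.
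\item \emph{The conclusion.} The separation $\ParP\not\subseteq\Ppoly$ implies $\#\cc{P}\not\subseteq\FPpoly$, and the converse is not known.
\item \emph{The axioms.} They assert only worst-case hardness, for an arbitrarily small $\epsilon$, and only against the circuits with which the system itself reasons.
\end{enumerate}

\subsection*{Consequences for the provability of circuit lower bounds}

The theorem can be read as a statement about Frege and $\EF$ with no added axioms: if $\ParP$ is easy, then circuit lower bounds are their hardest tautologies. More precisely, suppose that $\ParP\subseteq\Ppoly$. Then $\EF$ is polynomially bounded \emph{if and only if} it efficiently proves an exponential circuit lower bound for some family of functions. The family need not be explicit.

This statement scales. If $\EF$ efficiently proves merely superpolynomial circuit lower bounds, then an $\EF$ lower bound of the form $2^{N^{\Omega(1)}}$, for tautologies of size $N$, implies $\ParP\not\subseteq\Ppoly$ (Corollary~\ref{cor:tradeoff}). If it efficiently proves exponential ones, then lower bounds for $\EF+\forall\mathsf{red}$ are \emph{equivalent} to $\cc{PSPACE}\not\subseteq\Ppoly$ (Corollary~\ref{cor:qbf}). All of this holds also for Frege and $\NC$.

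Conjectures going back to Kraj\'i\v{c}ek \cite{Kra04} and Razborov \cite{Raz15} predict that $\EF$ has no such proofs (see \cite{GGLST26} for a recent discussion). Our result says that any superpolynomial $\EF$ lower bound must either establish a weak form of this prediction or separate $\ParP$ from $\Ppoly$. Theorem~\ref{thm:intro} itself assumes nothing about provability.

\subsection*{Outline of the proof}

An unsatisfiable 3CNF with clause polynomials $g_j$ has a Nullstellensatz certificate $\sum_jH_jg_j=1$ in which the $H_j$ are explicit exponential sums of low degree \cite{GP18}. If $\ModP\subseteq\calC$, then small \emph{Boolean} circuits evaluate the $H_j$ over a small field of characteristic $p$. A satisfying assignment $y$ would give $0=1$. The difficulty is that the proof system does not know that the circuits are correct. It can only evaluate them at polynomially many fixed points, and $y$ is a tuple of variables.

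We never prove that the circuits are correct. Instead we define a test that inspects them along a line, and we prove two things inside the system.
\begin{enumerate}
\item If $y$ is a satisfying assignment, then on every plane $\{y+tu+t'v\}$ the test fails on some row $t\ne0$ or some column $t'\neq0$. The proof exchanges two sums of polynomial length.
\item For $u,v$ drawn from a pseudorandom multiset built from $h$, translating a line by $y$ hardly changes the probability that the test fails. Otherwise $h$ would have a small circuit with $y$ as advice, against the axioms.
\end{enumerate}
The untranslated lines do not depend on $y$, so the system checks by evaluation that all of them pass. This contradicts the two items.

The ingredients have a long history. The first item adapts the row-and-column argument of Rubinfeld and Sudan \cite{RS96}, and testing Nullstellensatz identities is familiar from probabilistically checkable proofs \cite{BS08}. It is also known that small circuits for $\ParP$ give Merlin--Arthur proofs of unsatisfiability; see \cite{CGGM26} for a recent quantitative version. The generator in the second item combines low-degree extensions \cite{BFNW93}, Nisan--Wigderson designs \cite{NW94} and a derandomized XOR construction in the style of \cite{Imp95,IW97}. We analyse the last of these through a sampling property, an idea used by Hirahara and Shimizu \cite{HS23}. On the logical side, Je\v{r}\'abek \cite{Jer04,Jer05} formalized the Nisan--Wigderson generator and hardness amplification with polynomial-time reasoning, and there are feasible proofs for linearity testing \cite{Pic15,CLOW26} and the Schwartz--Zippel lemma \cite{AT25}. What is new here is the reduction of soundness to translation invariance, and a proof of both that needs only exact counting of explicitly listed sets.

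\subsection*{Open problems}

\paragraph{Removing the axioms.} We do not remove the hardness axioms, and for $\EF$ the obstacle found in \cite{PS23} applies. Suppose the theorem held without them and $\cc{NEXP}\subseteq\Ppoly$. Then $\EF$ would be polynomially bounded, so $\cc{PH}=\cc{NP}$. But also $\cc{NEXP}=\cc{MA}$ by \cite{IKW02}, contradicting the nondeterministic time hierarchy. This argument says nothing about uniform conclusions. Does a superpolynomial $\EF$ lower bound imply $\cc{P}\ne\cc{PSPACE}$?

\paragraph{Reaching $\cc{NP}$.} The other problem of \cite{AKPS24}, to conclude $\cc{NP}\not\subseteq\Ppoly$, remains open. By Proposition~\ref{prop:sim} it would suffice to find Nullstellensatz certificates of polynomial degree that can be evaluated in the polynomial hierarchy. Their correctness would not have to be provable in any particular system.

\section{Preliminaries}

We write $[n]=\{1,\dots,n\}$, and logarithms are binary. Expectations and densities refer to the uniform distribution on a finite set. A language $L$ is in $\ModP$ if there is a function $F\in\#\cc{P}$ such that $x\in L$ exactly when $F(x)\not\equiv0\pmod p$. Thus $\ParP=\cc{Mod}_2\cc{P}$.

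\subsection{Proof complexity}

\subsubsection{Frege systems}

A \emph{$\calC$-circuit} is a Boolean circuit if $\calC=\Ppoly$, a Boolean formula if $\calC=\NC$, and a bounded-depth formula with negations and unbounded conjunction, disjunction and threshold gates if $\calC=\TC$. Its size is its number of nodes. A multi-output $\calC$-circuit is a tuple of $\calC$-circuits. The lines of $\calC$-Frege are $\calC$-circuits. See \cite{Jer04} for the equivalence of $\Ppoly$-Frege and $\EF$, and \cite{BC96,CN10} for $\TC$-Frege. In Frege and $\EF$, threshold gates abbreviate the polynomial-size counting formulas of Buss \cite{Bus87}. We nest them only to constant depth, so the overhead is polynomial.

For a system $S$ and a set of formulas $A$, the system $S+A$ may use substitution instances of members of $A$ as axioms. It need not be sound. A system is \emph{polynomially bounded} if every tautology has a proof of polynomial size.

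For $\calC=\TC$ we adopt the following conventions. Whenever the given circuits have bounded depth, the circuits and proofs we construct have bounded depth, and all constants may depend on the given bound. Polynomial boundedness means that all 3DNF tautologies have polynomial-size proofs of one fixed depth.

All three systems can do the following at polynomial cost: \emph{evaluate} a circuit without variables, \emph{replace} a subcircuit by a provably equivalent one, and \emph{substitute} $\calC$-circuits for the variables of a proof.

\subsubsection{Truth-table formulas}

Let $h:\zo^n\to\zo$. The formula $\ttf_\calC(h,s)$ has \emph{description variables}, which specify the labels and predecessors of at most $s$ nodes. A label is an input, a constant or a gate. The formula also has a \emph{value variable} for each node and each $x\in\zo^n$. It says that if the description is that of a $\calC$-circuit, and the value of every node agrees with its label and the values of its predecessors, then the output differs from $h(x)$ for some $x$. Its size is at least $\max(2^n,s)$ and at most $(2^ns)^{O(1)}$. For $\TC$ there is one such formula for each depth bound. As axioms we allow all of them, but any family of proofs below uses only one depth.

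We use these formulas only through the following consequences, so the details of the encoding do not matter.

\begin{definition}
The set $\LB_\calC(h,s)$ consists of the statements
\[
\bigvee_{x\in\zo^n}\big(D(y,x)\not\equiv h(x)\big),
\]
where $D$ is a $\calC$-circuit of size at most $s$ with $n$ inputs $x$ and any further inputs $y$. In each disjunct, $x$ is a tuple of constants and $y$ is a tuple of variables.
\end{definition}

\begin{lemma}\label{lem:inst}
Every member of $\LB_\calC(h,s)$ has a $\calC$-Frege derivation of size $(2^ns)^{O(1)}$ from a substitution instance of $\ttf_\calC(h,s)$.
\end{lemma}

\begin{proof}
Treat each node of $D$ labelled $y_i$ as a constant, by substituting $y_i$ and $\neg y_i$ for the variables saying that its label is $1$ and $0$. Give the other description variables the values determined by $D$. For the value variable of a node at $x$, substitute the subcircuit of $D(y,x)$ rooted at that node. After constants are evaluated, each premise of $\ttf_\calC(h,s)$ is either a tautology in one variable $y_i$ or says that a gate applied to its subcircuits equals itself. The conclusion is the required statement.
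\end{proof}

The axioms $\ttf^{\mathrm{avg}}_{1/4}(h_n,2^{n/4})$ of \cite{AKPS24} say that every circuit of size $2^{n/4}$ agrees with $h_n$ on less than a $1/2+2^{-n/4}$ fraction of the inputs. For $n\geq 4$ this excludes agreement everywhere. So, after the description of $D$ is substituted, they too yield each member of $\LB_{\Ppoly}(h_n,2^{n/4})$ by an $\EF$ derivation of size $2^{O(n)}$.

\subsection{Bounded arithmetic}\label{sec:vtc}

We obtain propositional proofs of counting arguments from the two-sorted theory $\VTC$ \cite[\S IX.3]{CN10}. Its objects are small numbers and finite sets of numbers. We call the latter \emph{tables}, and they also code relations and number-valued functions. The theory defines cardinalities and sums of tables of numbers. It has comprehension and induction for \emph{counting formulas}, that is, formulas built from such terms with bounded number quantifiers and no quantifiers over tables.

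Induction on the number of summands proves the usual rules for finite sums: linearity, monotonicity, exchanging two sums, and grouping summands by the fibres of a function. Averages are fractions of integers. Hence, for a sample space given by a table, $\VTC$ proves the union bound, the averaging principle, Markov's inequality and $(\Ex X)^2\le\Ex X^2$. The last follows by expanding $\Ex(X-\Ex X)^2\ge0$.

Once the number parameters and the lengths of the tables are fixed, a counting formula translates into a constant-depth threshold formula whose variables are the bits of the tables.

\begin{theorem}[{\cite[\S X.4]{CN10}, \cite{BC96}}]\label{thm:trans}
Suppose that $\VTC$ proves a counting formula. Then its translations, for parameters and lengths at most $B$, have $\TC$-Frege proofs of constant depth and size $B^{O(1)}$. They also have Frege and $\EF$ proofs of size $B^{O(1)}$.\footnote{The theorem is often stated for $\Sigma^B_0$ formulas. To cover counting terms, add their tables of partial counts as free variables and the defining recurrences as hypotheses. After translating, substitute threshold formulas for the bits of these tables and prove the recurrences.}
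\end{theorem}

In our applications some tables are \emph{fixed}, meaning that constants are substituted for their bits. Any true property of the fixed tables that is expressed by a counting formula may be assumed in the $\VTC$ argument, because its translation has no variables and is proved by evaluation. In particular, the theory never has to construct the fixed tables.

\subsection{Finite fields and pairwise independence}

An element of a field $\bF_q$ of characteristic $p$ is coded by its coordinates over $\bF_p$, each written in binary and read modulo $p$. A function of a constant number of field elements has DNFs of size $q^{O(1)}$. An iterated sum is computed by counting modulo $p$ in each coordinate, so it has constant-depth threshold formulas of polynomial size. With the field operations as fixed tables, $\VTC$ proves by induction that such sums are linear and can be exchanged.

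With the convention $0^0=1$ we have $\sum_{t\in\bF_q}t^a=0$ for $0\le a\le q-2$. Therefore
\begin{equation}\label{eq:zero}
\sum_{t\in\bF_q}Q(t)=0\qquad\text{for every univariate polynomial $Q$ of degree at most $q-2$.}
\end{equation}

If $\xi_1,\dots,\xi_R$ are distinct elements of a finite field and $\alpha,\beta$ are independent uniform elements, then the $\alpha+\xi_j\beta$ are uniform and pairwise independent. If $z_1,\dots,z_R$ are uniform and pairwise independent elements of any finite set, and $W$ is a subset of density $\eta$, then
\begin{equation}\label{eq:var}
\Ex\Big[\Big(\frac1R\sum_{j=1}^R\mathbf 1_W(z_j)-\eta\Big)^2\Big]=\frac{\eta(1-\eta)}R .
\end{equation}
To prove this in $\VTC$, expand the square and group each cross term by the value of $(z_j,z_{j'})$. Pairwise independence enters as the hypothesis that all these fibres have the same size.

\section{Main result}

Fix $\calC$ and let $S$ be $\calC$-Frege. Let $\varphi$ be a 3CNF in variables $y_1,\dots,y_m$. We may assume that no variable occurs twice in a clause. The $j$-th \emph{clause polynomial} $g_j(u)$ is the product of $1-u_\nu$ over the literals $y_\nu$ of the $j$-th clause and of $u_\nu$ over its literals $\neg y_\nu$. It has degree at most $3$ and vanishes at every Boolean point satisfying that clause.

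\begin{definition}[Certificates]
A \emph{$\calC$-certificate} for $\varphi$ consists of a finite field $\bF=\bF_q$ and multi-output $\calC$-circuits $H_j$, one for each clause, such that
\begin{enumerate}[label=(\roman*)]
\item $H_j$ computes a polynomial function $\bF^m\to\bF$ of total degree at most $q-5$;
\item $\sum_jH_j(u)g_j(u)=1$ for all $u\in\bF^m$.
\end{enumerate}
Its \emph{size} is $q+|\varphi|$ plus the total size of the circuits.
\end{definition}

The circuits are Boolean, and conditions (i) and (ii) need only be true. No proof of them is part of the certificate. The polynomials in the next lemma are those of Grochow and Pitassi \cite{GP18}.

\begin{lemma}\label{lem:cert}
If $\ModP\subseteq\calC$ for some prime $p$, then every unsatisfiable 3CNF has a $\calC$-certificate of polynomial size.
\end{lemma}

\begin{proof}
Let $q$ be the least power of $p$ with $q\ge m+5$. Put $\chi_1(t)=t$ and $\chi_0(t)=1-t$. Let $A_j\subseteq\zo^m$ be the set of assignments whose first falsified clause is the $j$-th, and define
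\[
H_j(u)=\sum_{\alpha\in A_j}\ \prod_{\nu:\ y_\nu\text{ does not occur in clause }j}\chi_{\alpha_\nu}(u_\nu).
\]
This has degree at most $m\le q-5$. For $\alpha\in A_j$, the omitted factors $\chi_{\alpha_\nu}(u_\nu)$ multiply to $g_j(u)$. Since $\varphi$ is unsatisfiable, the sets $A_j$ partition $\zo^m$, and so
\[
\sum_jH_j(u)g_j(u)=\sum_{\alpha\in\zo^m}\prod_{\nu=1}^m\chi_{\alpha_\nu}(u_\nu)=\prod_{\nu=1}^m\big(\chi_0(u_\nu)+\chi_1(u_\nu)\big)=1.
\]

Consider the language of tuples $(\varphi,\bF,j,u,i,b)$, with $\bF$ given by its multiplication table and $0\le b<p$, such that the $i$-th coordinate of $H_j(u)$ differs from $b$. The $i$-th coordinate of each summand is an integer in $\{0,\dots,p-1\}$ computable in polynomial time. The sum of these integers plus $p-b$ is a $\#\cc{P}$ function, and it witnesses that the language is in $\ModP$. Take polynomial-size $\calC$-circuits for the language and fix all inputs except $u$. Each bit of $H_j(u)$ is a function of $p$ of the resulting circuits.
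\end{proof}

Our goal is now to turn certificates into proofs.

\subsection{The line test}

Fix a $\calC$-certificate of size $N$ for $\varphi$.

\begin{definition}[The line test]
For $u,v\in\bF^m$, let $\Pass(u,v)$ be the conjunction of the conditions
\[
\sum_jH_j(u)g_j(u)=1
\qquad\text{and}\qquad
\sum_{t\in\bF}t^aH_j(u+tv)=0\quad\text{for all $j$ and all $a\in\{0,1,2,3\}$.}
\]
\end{definition}

Written out directly, $\Pass$ is a $\calC$-circuit of size $N^{O(1)}$. By \eqref{eq:zero} and the definition of a certificate, it accepts every pair $(u,v)$. The system $S$ can verify this for any fixed pair by evaluation. In the next lemma the variables $y$ of $\varphi$ are regarded as a point of $\zo^m\subseteq\bF^m$.

\begin{lemma}[Soundness on a plane]\label{lem:plane}
For all fixed $u,v\in\bF^m$, there is an $S$-proof of size $N^{O(1)}$ of
\[
\varphi(y)\to\bigvee_{t\in\bF\setminus\{0\}}\big(\neg\Pass(y+tu,v)\vee\neg\Pass(y+tv,u)\big).
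\]
\end{lemma}

\begin{proof}
Assume that $\varphi(y)$ holds and that all the listed tests pass. Put $w_j(t,t')=H_j(y+tu+t'v)$. For $t\ne0$, the test $\Pass(y+tu,v)$ gives
\begin{equation}\label{eq:rows}
\sum_jw_j(t,0)\,g_j(y+tu)=1\qquad\text{and}\qquad w_j(t,0)=-\sum_{t'\ne0}w_j(t,t').
\end{equation}
For $t'\ne0$ and $a\in\{1,2,3\}$, the test $\Pass(y+t'v,u)$ gives $\sum_{t\ne0}t^aw_j(t,t')=0$, since the term with $t=0$ vanishes. Hence, for these $a$,
\begin{equation}\label{eq:moments}
\sum_{t\ne0}t^aw_j(t,0)=-\sum_{t'\ne0}\sum_{t\ne0}t^aw_j(t,t')=0.
\end{equation}
Since $g_j(y)=0$, there are $\kappa_{j,a}\in\bF$ with $g_j(y+tu)=\sum_{a=1}^3\kappa_{j,a}t^a$ for all $t$. Summing the first equation of \eqref{eq:rows} over the $q-1$ nonzero values of $t$ and applying \eqref{eq:moments}, we get
\[
-1=\sum_{t\ne0}\sum_jw_j(t,0)\,g_j(y+tu)=\sum_j\sum_{a=1}^3\kappa_{j,a}\sum_{t\ne0}t^aw_j(t,0)=0,
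\]
a contradiction.

We now carry this out in $S$. The two kinds of test feed $H_j$ with $(y+tu)+t'v$ and with $(y+t'v)+tu$. Corresponding bits of these vectors depend on a single variable $y_\nu$, so $S$ proves them equivalent by trying both of its values. By replacement, both tests refer to the same circuits $w_j(t,t')$. The rest of the argument is valid for an arbitrary table $w$ of field elements, and uses only linearity and exchange of sums. The coefficients $\kappa_{j,a}$ depend on at most three bits of $y$ and are read from a fixed table. So this part is a proof in $\VTC$. Apply Theorem~\ref{thm:trans} and substitute the circuits for the bits of $w$.
\end{proof}

\subsection{A provably translation-invariant generator}\label{sec:gen}

Let $h:\zo^n\to\zo$ be arbitrary. Let $M=2^\mu$, with $\mu$ an integer, satisfy
\begin{equation}\label{eq:M}
M\ge\max(256,\,n,\,2qm)\qquad\text{and}\qquad M^3\le2^n.
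\end{equation}
Put
\[
k=\lceil n/\mu\rceil,\qquad \ell=2k\mu,\qquad R=M^6,\qquad B=M^{k^2}.
\]
Then $3\le k\le M$ and $2^n\le M^k\le B\le 2^{4n^2/\mu}$. We call a proof \emph{short} if its size is $B^{O(1)}$. The objects in the next four paragraphs are constructed outside the proof system.

\paragraph{Encoding $h$.} Let $\bK$ be the field with $M^2$ elements. We regard $V=\zo^\ell$ both as $\bK^k$ and as the field with $2^\ell$ elements. In both views, addition is bitwise XOR. Define $\iota:\zo^n\to V$ by padding $x$ with zeros to $k\mu$ bits, cutting it into $k$ blocks, and padding each block to $2\mu$ bits. The image of $\iota$ lies in a grid with $M$ values in each coordinate. So there is a polynomial $\hat h$ over $\bK$, of degree less than $M$ in each variable, with $\hat h(\iota(x))=h(x)$. Its total degree is at most $k(M-1)\le M^2-2$. Let $f:V\to\zo$ be $\hat h$ followed by an $\bF_2$-linear map $\bK\to\bF_2$ that sends $1$ to $1$. By \eqref{eq:zero},
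\begin{equation}\label{eq:self}
h(x)=\bigoplus_{\tau\in\bK\setminus\{0\}}f(\iota(x)+\tau v)\qquad\text{for all $x\in\zo^n$ and $v\in V$.}
\end{equation}

\paragraph{The design.} Choose sets $I_{i,j}\subseteq[\ell]\times[2k]$, for $i\in[M]$ and $j\in[R]$, such that each is the graph of a function $[\ell]\to[2k]$ and sets with different indices share fewer than $7\mu$ elements. These $M^7$ sets can be chosen greedily, because the fraction of functions that agree with a given one in at least $7\mu$ places is at most
\[
\binom{\ell}{7\mu}(2k)^{-7\mu}\le(\mathrm e/7)^{7\mu}<M^{-7}.
\]

\paragraph{The generator.} A \emph{seed} is a triple $\sigma=(w,\alpha,\beta)$ in $\Lambda=\zo^{[\ell]\times[2k]}\times V\times V$. There are $M^{4k^2+4k}=B^{O(1)}$ seeds. Since $|V|=M^{2k}\ge R$, we can fix distinct $\xi_1,\dots,\xi_R$ in the field $V$. Set
\[
z_{i,j}(\sigma)=w|_{I_{i,j}}+\alpha+\xi_j\beta\ \in V.
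\]
For each $i$, the points $z_{i,1}(\sigma),\dots,z_{i,R}(\sigma)$ are uniform and pairwise independent. Given vectors $\gamma_1,\dots,\gamma_M\in\bF^m$, and reading the values of $f$ as $0,1\in\bF$, define
\[
G(\sigma)=\sum_{i\in[M]}\sum_{j\in[R]}f(z_{i,j}(\sigma))\,\gamma_i\ \in\bF^m.
\]

\paragraph{The decoder.} Fix $i\in[M]$. A \emph{context} is a pair $\rho=(j,\sigma)$ in $\Gamma=[R]\times\Lambda$. For $z\in V$, let $\rho[z]$ be the seed obtained from $\sigma=(w,\alpha,\beta)$ by overwriting $w|_{I_{i,j}}$ with $z+\alpha+\xi_j\beta$. Then
\begin{equation}\label{eq:fibre}
\text{for fixed $j$ and $z$, the map $\sigma\mapsto(j,\sigma)[z]$ is $|V|$-to-one onto $\{\sigma'\in\Lambda: z_{i,j}(\sigma')=z\}$.}
\end{equation}
The size of $\Gamma$ is a power of two and at least $R$. Identifying $\Gamma$ with a field, we get contexts $\rho_1(\omega),\dots,\rho_R(\omega)$ that are uniform and pairwise independent when $\omega\in\Gamma^2$ is uniform.

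Let $Z_0,Z_1:\Lambda\to\zo$ be any two tables. An \emph{advice} is a triple $(\omega,\theta,\bar v)$ with $\omega\in\Gamma^2$, $\theta\in\{0,\dots,R\}$ and $\bar v\in V^{2k-1}$. There are $B^{O(1)}$ such triples. Writing $[\,\cdot\,]$ for the truth value of a condition, define
\begin{equation}\label{eq:dec}
\begin{aligned}
A_{\omega,\theta}(z)&=\Big[\,\sum_{r=1}^RZ_{f(z)}\big(\rho_r(\omega)[z]\big)<\theta\,\Big],\\
\Delta_{\omega,\theta,\bar v}(x)&=\Maj_{1\le l\le 2k-1}\ \bigoplus_{\tau\in\bK\setminus\{0\}}A_{\omega,\theta}(\iota(x)+\tau v_l).
\end{aligned}
\end{equation}
The function $A_{\omega,\theta}$ is meant to compute $f$, although its definition mentions $f(z)$. In Lemma~\ref{lem:inv}, the bit $Z_{f(z)}(\rho[z])$ will be computable without knowing $f(z)$.

\begin{lemma}[Decoding]\label{lem:dec}
Regard the entries of $Z_0$ and $Z_1$ as propositional variables. Then $S$ has a short proof of
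\[
\sum_{\sigma\in\Lambda}Z_0(\sigma)\ge\sum_{\sigma\in\Lambda}Z_1(\sigma)+\frac{|\Lambda|}M
\ \ \to\ \
\bigvee_{(\omega,\theta,\bar v)}\ \bigwedge_{x\in\zo^n}\big(\Delta_{\omega,\theta,\bar v}(x)\equiv h(x)\big).
\]
\end{lemma}

\begin{proof}
Put $\zeta=1/(4M)$ and $\delta=1/(R\zeta^2)=16/M^4$. For $b\in\zo$, let $\pi_b=\Ex_\sigma Z_b(\sigma)$ and $\bar Z_b(z)=\Ex_\rho Z_b(\rho[z])$. The premise says that $\pi_0-\pi_1\ge4\zeta$.

\emph{Step 1: for most $z$, conditioning on $z$ preserves the gap.} We claim that each of the sets
\[
W_0=\{z:\bar Z_0(z)\le\pi_0-\zeta\},\qquad W_1=\{z:\bar Z_1(z)\ge\pi_1+\zeta\}
\]
has density at most $\delta$ in $V$. Let $\eta$ be the density of $W_b$, and put
\[
X(\sigma)=\frac1R\sum_{j=1}^R\mathbf 1_{W_b}(z_{i,j}(\sigma))-\eta.
\]
For each $j$, group the seeds by the value of $z_{i,j}$ and apply \eqref{eq:fibre}. This gives
\[
\Ex_\sigma[Z_b(\sigma)X(\sigma)]=\Ex_z\big[\mathbf 1_{W_b}(z)\,(\bar Z_b(z)-\pi_b)\big],
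\]
and the right-hand side has absolute value at least $\eta\zeta$. By \eqref{eq:var},
\[
(\eta\zeta)^2\le\big(\Ex[Z_bX]\big)^2\le\Ex[(Z_bX)^2]\le\Ex[X^2]\le\eta/R.
\]
Hence $\eta\le\delta$.

\emph{Step 2: computing $f$ on most inputs.} Let $\theta=\lceil R(\pi_0+\pi_1)/2\rceil$. Fix $z\notin W_0\cup W_1$, let $b=f(z)$, and put $Q=\sum_rZ_b(\rho_r(\omega)[z])$. Apply \eqref{eq:var} to the set $\{\rho:Z_b(\rho[z])=1\}$, and then Markov's inequality. It follows that $|Q/R-\bar Z_b(z)|<\zeta$ for all but a $\delta$ fraction of the $\omega$. For such $\omega$:
\begin{itemize}
\item if $b=0$, then $Q/R>\pi_0-2\zeta\ge(\pi_0+\pi_1)/2$, and so $Q\ge\theta$;
\item if $b=1$, then $Q/R<\pi_1+2\zeta\le(\pi_0+\pi_1)/2$, and so $Q<\theta$.
\end{itemize}
In both cases $A_{\omega,\theta}(z)=f(z)$. So the pairs $(\omega,z)$ with $A_{\omega,\theta}(z)\neq f(z)$ have density at most $3\delta$. Fix an $\omega$ for which $A_{\omega,\theta}$ differs from $f$ on at most a $3\delta$ fraction of $V$.

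\emph{Step 3: computing $h$ on all inputs.} Call $v\in V$ \emph{bad for $x$} if $A_{\omega,\theta}$ differs from $f$ at $\iota(x)+\tau v$ for some $\tau\ne0$. For each $\tau\ne0$, the map $v\mapsto\iota(x)+\tau v$ permutes $V$. So the bad $v$ have density at most $3\delta M^2=48/M^2\le1/(4M)$. By \eqref{eq:self}, if $\Delta_{\omega,\theta,\bar v}(x)\ne h(x)$, then at least $k$ entries of $\bar v$ are bad for $x$. A union bound over sets of $k$ positions shows that the density of such tuples $\bar v$ is at most
\[
2^{2k-1}(4M)^{-k}=M^{-k}/2\le2^{-n}/2.
\]
By a union bound over $x$, some $\bar v$ works for all $x$.

\emph{Formalization.} The only variable tables are $Z_0$ and $Z_1$. The fixed tables are $h$, $f$, the coordinates of the tuples $\bar v$, and the maps $\iota(x)+\tau v$, $z_{i,j}(\sigma)$, $\rho[z]$ and $\rho_r(\omega)$. Each has size $B^{O(1)}$. About them we used \eqref{eq:self}, \eqref{eq:fibre}, the two statements of pairwise independence, the permutation property in Step 3, and numerical relations between the parameters. These are true counting formulas, and we take them as hypotheses. Every average above is over a set of size $B^{O(1)}$, and all numerators and denominators are $B^{O(1)}$.

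Besides \eqref{eq:var} and the rules of Section~\ref{sec:vtc}, we used one further fact. If $b'$ elements of $V$ are bad, then exactly $(b')^k|V|^{k-1}$ tuples are bad at $k$ specified positions. Coding tuples as numbers in base $|V|$, the theory proves this product rule by induction on the length of a prefix. The powers that occur in it are at most $|V|^{2k-1}\le B^4$. So the whole argument is a single proof in $\VTC$. Theorem~\ref{thm:trans}, followed by evaluation of the fixed tables, gives the lemma.
\end{proof}

The next lemma is the only place where the hardness axioms are used.

\begin{lemma}[Translation invariance]\label{lem:inv}
There is a constant $c_0\ge3$ with the following property. Let $T(y;u)$ be a $\calC$-circuit of size at most $M$, where $u$ codes a vector in $\bF^m$. Let $i\in[M]$ and $s\ge M^{c_0}$. Then there is a short $S$-derivation from $\LB_\calC(h,s)$ of
\[
\sum_{\sigma\in\Lambda}T(y;G(\sigma)+\gamma_i)<\sum_{\sigma\in\Lambda}T(y;G(\sigma))+\frac{|\Lambda|}M.
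\]
\end{lemma}

\begin{proof}
In Lemma~\ref{lem:dec}, substitute
\[
Z_0(\sigma):=T(y;G(\sigma)+\gamma_i),\qquad Z_1(\sigma):=T(y;G(\sigma)).
\]
It suffices to refute each disjunct of the conclusion of that lemma.

For a context $\rho=(j,\sigma)$, define
\[
U_\rho(z)=\gamma_i+\sum_{(i',j')\ne(i,j)}f\big(z_{i',j'}(\rho[z])\big)\,\gamma_{i'}.
\]
Since $z_{i,j}(\rho[z])=z$, we have $U_\rho(z)=G(\rho[z])+(1-f(z))\gamma_i$. Thus, for every fixed $z$,
\begin{equation}\label{eq:same}
T(y;U_\rho(z))\quad\text{is the circuit}\quad Z_{f(z)}(\rho[z]).
\end{equation}
Now fix $\rho$ and let $z$ vary. For $(i',j')\ne(i,j)$, the bit $f(z_{i',j'}(\rho[z]))$ depends on at most $|I_{i,j}\cap I_{i',j'}|<7\mu$ bits of $z$, so it has a DNF with at most $M^7$ terms. The vector $U_\rho(z)$ is a sum of at most $M^7$ fixed vectors selected by these bits. Hence $U_\rho$ has constant-depth threshold formulas of size $M^{O(1)}$.

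For each advice, use these formulas to build the $\calC$-circuit
\[
D_{\omega,\theta,\bar v}(y,x)=\Maj_{1\le l\le2k-1}\ \bigoplus_{\tau\in\bK\setminus\{0\}}\Big[\,\sum_{r=1}^RT\big(y;U_{\rho_r(\omega)}(\iota(x)+\tau v_l)\big)<\theta\,\Big],
\]
with the same three outer layers as in \eqref{eq:dec}. Each bit of $\iota(x)+\tau v_l$ is a constant or a literal of $x$. The outer layers have fan-in at most $2M$, $M^2$ and $M^6$. So the size of this circuit is at most $M^{c_0}$, for a constant $c_0$ independent of $n$ and $k$. When $\calC=\TC$, its depth exceeds that of $T$ by a constant. Therefore $\LB_\calC(h,s)$ contains
\[
\bigvee_{x\in\zo^n}\big(D_{\omega,\theta,\bar v}(y,x)\not\equiv h(x)\big).
\]
For fixed $x$, the subcircuits $U_{\rho_r(\omega)}(\iota(x)+\tau v_l)$ have no variables. Evaluating them and using \eqref{eq:same}, the system proves $D_{\omega,\theta,\bar v}(y,x)\equiv\Delta_{\omega,\theta,\bar v}(x)$. This refutes the disjunct belonging to $(\omega,\theta,\bar v)$. There are $B^{O(1)}$ disjuncts and $2^n\le B$ values of $x$, so the derivation is short.
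\end{proof}

\subsection{From certificates to proofs}

\begin{proposition}[Simulation]\label{prop:sim}
There is a constant $c_1$ such that the following holds. Let $\varphi$ be a 3CNF with a $\calC$-certificate of size $N$, let $h:\zo^n\to\zo$ be arbitrary, and suppose that $(N+n)^{c_1}\le s\le2^n$. Then $\neg\varphi$ has an $S$-derivation from $\LB_\calC(h,s)$ of size $2^{O(n^2/\log s)}$.
\end{proposition}

\begin{proof}
For $0\le\nu\le m$, let $y^{(\nu)}=(y_1,\dots,y_\nu,0,\dots,0)$. For fixed $t\in\bF\setminus\{0\}$ and $v\in\bF^m$, let
\[
T^{t,v}_\nu(y;u)=\neg\Pass(y^{(\nu)}+tu,\,v).
\]
These are $\calC$-circuits of size $N^{O(1)}$. Let $M$ be the largest power of two with $M^{c_0}\le s$. If $c_1$ is large enough, then $M$ bounds the size of these circuits and satisfies \eqref{eq:M}. Since $\log M=\Omega(\log s)$, short proofs have size $2^{O(n^2/\log s)}$.

Let $\mathbf e_1,\dots,\mathbf e_m$ be the standard basis of $\bF^m$. Let $\gamma_1,\dots,\gamma_M$ list the $(q-1)m$ vectors $t^{-1}\mathbf e_\nu$, padded with zero vectors, and let $G$ be the resulting generator from Section~\ref{sec:gen}.

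Fix $t\ne0$ and $\sigma'\in\Lambda$. Write $T_\nu$ for $T_\nu^{t,G(\sigma')}$, and put $F_\nu=\sum_{\sigma\in\Lambda}T_\nu(y;G(\sigma))$. The circuits $T_0(y;G(\sigma))$ contain no variables, and they are false because $\Pass$ accepts every pair. So $S$ proves $F_0=0$ by evaluation.

Let $\nu\ge1$. By comparing the inputs of $\Pass$ bit by bit, as in Lemma~\ref{lem:plane}, the system proves for each $\sigma$ that
\begin{align*}
\neg y_\nu&\to\big(T_\nu(y;G(\sigma))\equiv T_{\nu-1}(y;G(\sigma))\big),\\
y_\nu&\to\big(T_\nu(y;G(\sigma))\equiv T_{\nu-1}(y;G(\sigma)+t^{-1}\mathbf e_\nu)\big).
\end{align*}
In the first case $F_\nu=F_{\nu-1}$. In the second, Lemma~\ref{lem:inv} applied to $T_{\nu-1}$ gives $F_\nu<F_{\nu-1}+|\Lambda|/M$. Summing over $\nu$, we obtain $F_m\le m|\Lambda|/M$.

Call a triple $(t,\sigma,\sigma')$ with $t\neq0$ \emph{failing} if $\neg\Pass(y+tG(\sigma),G(\sigma'))$ holds. Summing the last bound over $t$ and $\sigma'$, and using $M\ge2qm$, shows that the number of failing triples is at most
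\[
(q-1)\,m\,|\Lambda|^2/M<|\Lambda|^2/2.
\]
Now assume $\varphi(y)$. Apply Lemma~\ref{lem:plane} with $u=G(\sigma)$ and $v=G(\sigma')$, for each of the $|\Lambda|^2$ pairs $(\sigma,\sigma')$. It gives a $t$ such that $(t,\sigma,\sigma')$ or $(t,\sigma',\sigma)$ is failing. So twice the number of failing triples is at least $|\Lambda|^2$, a contradiction.

The summations in the last two paragraphs are $\VTC$ arguments about tables of $B^{O(1)}$ truth values, so Theorem~\ref{thm:trans} and substitution give short proofs of them. Lemmas~\ref{lem:plane} and~\ref{lem:inv} were used $B^{O(1)}$ times. The whole derivation of $\neg\varphi$ is therefore short.
\end{proof}

\begin{corollary}\label{cor:all}
Suppose that $\ModP\subseteq\calC$ for some prime $p$. There is a constant $c$ such that, for every $h:\zo^n\to\zo$ and all $N,s$ with $(N+n)^c\le s\le2^n$, every tautology of size $N$ has an $S$-derivation of size $2^{O(n^2/\log s)}$ from substitution instances of members of $\LB_\calC(h,s)$. For $\calC=\TC$, the tautology is assumed to be a 3DNF.
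\end{corollary}

\begin{proof}
For a 3DNF, apply Lemma~\ref{lem:cert} and Proposition~\ref{prop:sim} to its negation. For an arbitrary tautology $\psi$, introduce a variable for each subformula. Let $\varphi$ be the unsatisfiable 3CNF saying that these variables respect the connectives and that the variable for $\psi$ is false. Derive $\neg\varphi$ and substitute each subformula for its variable. Every clause except $\neg\psi$ then has a proof of polynomial size, and $\psi$ follows.
\end{proof}

\begin{theorem}[Main theorem]\label{thm:main}
Let $\calC\in\{\TC,\NC,\Ppoly\}$. Let $h=\{h_n\}$ be a family of Boolean functions, let $0<\epsilon<1$ and let $n_0\in\mathbb N$. If
\[
\calC\text{-Frege}+\{\ttf_\calC(h_n,2^{\epsilon n})\}_{n\ge n_0}
\]
is not polynomially bounded, then $\ModP\not\subseteq\calC$ for every prime $p$.
\end{theorem}

\begin{proof}
Suppose that $\ModP\subseteq\calC$ for some prime $p$, and let $c$ be as in Corollary~\ref{cor:all}. Given a tautology of size $N$, take the least $n\ge n_0$ with $2^{\epsilon n}\ge(N+n)^c$. Then $n=O(\log N)$. With $s=2^{\epsilon n}$, the corollary gives a derivation of size $2^{O(n/\epsilon)}=N^{O(1)}$. By Lemma~\ref{lem:inst}, each of its assumptions has a derivation of size $N^{O(1)}$ from an instance of $\ttf_\calC(h_n,s)$. So the system is polynomially bounded.
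\end{proof}

By the remark after Lemma~\ref{lem:inst}, the same proof works for $\EF$ with the average-case axioms of \cite{AKPS24}. Polynomial boundedness passes to every system that simulates this one, including the extensions of $\mathsf G$ and $\iEF$ by those axioms. Since $\#\cc{P}\subseteq\FPpoly$ implies $\ParP\subseteq\Ppoly$, the main theorem of \cite{AKPS24} follows.

We finish with the consequences for systems without added axioms. From now on, $(S,\calC)$ is $(\text{Frege},\NC)$ or $(\EF,\Ppoly)$. Let $L_S(s)$ be the least size of an $S$-proof of any formula $\ttf_\calC(h,s')$ with $s'\ge s$, where $h$ may be any function on any number of variables.

\begin{corollary}\label{cor:tradeoff}
Suppose that $\ModP\subseteq\calC$ for some prime $p$. There is a constant $c'$ such that every tautology of size $N\ge2$ has an $S$-proof of size $L^{O(\log L/\log N)}$, where $L=L_S(N^{c'})$. In particular:
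\begin{enumerate}[label=(\roman*)]
\item $S$ is polynomially bounded if and only if, for some family $h$ and some $0<\epsilon<1$, it has proofs of size $2^{O(n)}$ of $\ttf_\calC(h_n,2^{\epsilon n})$ for all large $n$;
\item if for every constant $a$ there is a family $h$ such that $S$ has proofs of size $2^{O(n)}$ of $\ttf_\calC(h_n,n^a)$ for all large $n$, then all tautologies of size $N$ have $S$-proofs of size $2^{N^{o(1)}}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $c'\ge2c$ large enough and put $s=N^{c'}$. Let $\ttf_\calC(h,s')$ attain $L=L_S(s)$, where $h$ has $n$ variables. A proof contains its conclusion, so $2^n\le L$. By soundness, $h$ has no $\calC$-circuit of size $s'$. Every function of $n$ variables has formulas of size $o(2^n)$ by Lupanov's theorem (see \cite[Ch.~1]{Juk12}), and $s'\geq 2^{c'}$ is large. Hence $s\le s'\le2^n\le L$.

If $n\ge N$, checking all assignments gives a proof of size $2^{O(N)}\le L^{O(1)}$. If $n<N$, then $(N+n)^c\le s$, and Corollary~\ref{cor:all} gives a derivation of size $2^{O(n^2/\log s)}\le L^{O(\log L/\log N)}$. Its assumptions are instances of members of $\LB_\calC(h,s)\subseteq\LB_\calC(h,s')$. Each such member has an $S$-proof of size $L^{O(1)}$ by Lemma~\ref{lem:inst}. This proves the general bound.

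In (i), short proofs of the lower bounds give $L_S(s)=s^{O(1)}$, and then the general bound is polynomial. Conversely, by counting, for all large $n$ some formula $\ttf_\calC(h_n,2^{n/4})$ is a tautology, and its size is $2^{O(n)}$. In (ii), taking $n=\lceil s^{1/a}\rceil$ gives $\log L_S(s)=O(s^{1/a})$ for every $a$. Hence $\log L=N^{o(1)}$, and the general bound is $2^{N^{o(1)}}$.
\end{proof}

\begin{corollary}\label{cor:qbf}
Suppose that, for some family $h$ and some $0<\epsilon<1$, the system $S$ has proofs of size $2^{O(n)}$ of $\ttf_\calC(h_n,2^{\epsilon n})$ for all large $n$. Then $S+\forall\mathsf{red}$ is polynomially bounded if and only if $\cc{PSPACE}\subseteq\calC$.
\end{corollary}

\begin{proof}
By \cite{BBCP20}, the system $S+\forall\mathsf{red}$ is polynomially bounded if and only if $\cc{PSPACE}\subseteq\calC$ and $S$ is polynomially bounded. Since $\ParP\subseteq\cc{PSPACE}$, the first condition implies the second by Corollary~\ref{cor:tradeoff}(i).
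\end{proof}

\begin{thebibliography}{GGLST26}
\small
\bibitem[AKPS24]{AKPS24} N.~Arteche, E.~Khaniki, J.~Pich and R.~Santhanam. From proof complexity to circuit complexity via interactive protocols. \emph{ICALP}, LIPIcs 297, article 12, 2024.
\bibitem[AT25]{AT25} A.~Atserias and I.~Tzameret. Feasibly constructive proof of Schwartz--Zippel lemma and the complexity of finding hitting sets. \emph{STOC}, 2025.
\bibitem[BBCP20]{BBCP20} O.~Beyersdorff, I.~Bonacina, L.~Chew and J.~Pich. Frege systems for quantified Boolean logic. \emph{J.~ACM} 67(2), 2020.
\bibitem[BC96]{BC96} S.~Buss and P.~Clote. Cutting planes, connectivity, and threshold logic. \emph{Arch.\ Math.\ Logic} 35, 1996.
\bibitem[BFNW93]{BFNW93} L.~Babai, L.~Fortnow, N.~Nisan and A.~Wigderson. BPP has subexponential time simulations unless EXPTIME has publishable proofs. \emph{Comput.\ Complexity} 3, 1993.
\bibitem[BS08]{BS08} E.~Ben-Sasson and M.~Sudan. Short PCPs with polylog query complexity. \emph{SIAM J.\ Comput.} 38(2), 2008.
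\bibitem[Bus87]{Bus87} S.~Buss. Polynomial size proofs of the propositional pigeonhole principle. \emph{J.~Symb.\ Logic} 52(4), 1987.
\bibitem[CGGM26]{CGGM26} N.~Chukhin, K.~Gajulapalli, A.~Golovnev and I.~Mihajlin. A little derandomization goes a long way: unconditional circuit lower bounds using low-degree PIT. arXiv:2611.07972, 2026.
\bibitem[CLOW26]{CLOW26} L.~Chen, J.~Li, I.~C.~Oliveira and R.~Williams. A theory for probabilistic polynomial-time reasoning. arXiv:2602.09302, 2026.
\bibitem[CN10]{CN10} S.~Cook and P.~Nguyen. \emph{Logical Foundations of Proof Complexity}. Cambridge University Press, 2010.
\bibitem[GGLST26]{GGLST26} M.~Garl\'ik, S.~Gryaznov, J.~Lu, R.~Santhanam and I.~Tzameret. Meta-mathematics of algebraic complexity. arXiv:2610.33938, 2026.
\bibitem[GP18]{GP18} J.~Grochow and T.~Pitassi. Circuit complexity, proof complexity, and polynomial identity testing: the Ideal Proof System. \emph{J.~ACM} 65(6), 2018.
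\bibitem[HS23]{HS23} S.~Hirahara and N.~Shimizu. Hardness self-amplification: simplified, optimized, and unified. \emph{STOC}, 2023.
\bibitem[IKW02]{IKW02} R.~Impagliazzo, V.~Kabanets and A.~Wigderson. In search of an easy witness: exponential time vs.\ probabilistic polynomial time. \emph{J.~Comput.\ Syst.\ Sci.} 65(4), 2002.
\bibitem[Imp95]{Imp95} R.~Impagliazzo. Hard-core distributions for somewhat hard problems. \emph{FOCS}, 1995.
\bibitem[IW97]{IW97} R.~Impagliazzo and A.~Wigderson. P${}={}$BPP if E requires exponential circuits: derandomizing the XOR lemma. \emph{STOC}, 1997.
\bibitem[Je\v{r}04]{Jer04} E.~Je\v{r}\'abek. Dual weak pigeonhole principle, Boolean complexity, and derandomization. \emph{Ann.\ Pure Appl.\ Logic} 129, 2004.
\bibitem[Je\v{r}05]{Jer05} E.~Je\v{r}\'abek. \emph{Weak Pigeonhole Principle, and Randomized Computation}. PhD thesis, Charles University, 2005.
\bibitem[Juk12]{Juk12} S.~Jukna. \emph{Boolean Function Complexity}. Springer, 2012.
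\bibitem[Kra04]{Kra04} J.~Kraj\'i\v{c}ek. Dual weak pigeonhole principle, pseudo-surjective functions, and provability of circuit lower bounds. \emph{J.~Symb.\ Logic} 69(1), 2004.
\bibitem[NW94]{NW94} N.~Nisan and A.~Wigderson. Hardness vs randomness. \emph{J.~Comput.\ Syst.\ Sci.} 49(2), 1994.
\bibitem[Pic15]{Pic15} J.~Pich. Logical strength of complexity theory and a formalization of the PCP theorem in bounded arithmetic. \emph{Log.\ Methods Comput.\ Sci.} 11(2), 2015.
\bibitem[PS23]{PS23} J.~Pich and R.~Santhanam. Towards P${}\ne{}$NP from Extended Frege lower bounds. arXiv:2312.08163, 2023.
\bibitem[Raz15]{Raz15} A.~Razborov. Pseudorandom generators hard for $k$-DNF resolution and polynomial calculus resolution. \emph{Ann.\ of Math.} 181(2), 2015.
\bibitem[RS96]{RS96} R.~Rubinfeld and M.~Sudan. Robust characterizations of polynomials with applications to program testing. \emph{SIAM J.\ Comput.} 25(2), 1996.
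\end{thebibliography}

\end{document}
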